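\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Piecewise analytic expanding maps]{Statistical stability\\ of piecewise analytic expanding maps}
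\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study real analytic families of piecewise expanding maps in any dimension, with no assumption relating the rate of expansion to the complexity of the partition. We prove that the invariant densities are H\"older continuous in the $L^1$-norm, with any prescribed exponent less than one, except possibly where one of locally finitely many periodic orbits collides with the border of the partition. In particular, in a one-parameter family the statistically unstable parameters are isolated.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the dependence on parameters of the absolutely continuous invariant measures of piecewise expanding maps. We are mainly concerned with maps in dimension larger than one whose expansion may be arbitrarily weak.

Following \cite{AV}, a map is called \emph{statistically stable} if its invariant densities change little in $L^1$ when the map is perturbed. For piecewise expanding interval maps these densities were obtained by Lasota and Yorke \cite{LY}. Keller \cite{K} proved their stability whenever the inequality of Lasota and Yorke holds with uniform constants, which is the case if no turning point is periodic. He also showed that, near a periodic turning point, the densities may collapse to a Dirac mass. This phenomenon has since been studied in detail; see \cite{EM,BK} and the references therein.

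In higher dimensions the iterates of the partition may be very complicated, and the usual approach is to assume that expansion prevails over complexity \cite{GB,S,L}. Some assumption is needed, as there are piecewise $C^r$ expanding maps of the plane without absolutely continuous invariant probability measures \cite{T2,Bu2}. Buzzi \cite{Bu1} and Tsujii \cite{T1} showed that such measures always exist for piecewise analytic expanding maps of the plane, and Tsujii \cite{T3} did the same for piecewise affine expanding maps in any dimension. These theorems concern one map at a time.

Stability in higher dimensions was established by Cowieson \cite{Co1,Co2} for generic piecewise smooth maps. Alves, Pumari\~no and Vigil \cite{APV} proved it for families satisfying uniform conditions on expansion and geometry, and Alves and Etubi \cite{AE} obtained a modulus of continuity under conditions of this kind. None of this tells us what happens in an arbitrary given family. Such a family need not contain any generic map, and its maps may all have periodic points on the border of the partition.

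Here we determine where stability can fail in an analytic family. It fails only if a periodic orbit lies on the border and leaves it as the parameter moves, and locally only finitely many periodic orbits matter. No genericity, transversality or complexity assumption is made.

\subsection{Piecewise analytic expanding maps}

Let $I=[0,1]^d$, let $m$ be Lebesgue measure on $\RR^d$, and let $\Lambda\subset\RR^q$ be an open set of parameters. For each $a$ in a finite set $\cA$ we are given an open set $U_a\subset\RR^d$, a compact set $K_a\subset U_a\cap I$, and real analytic maps
$$
f_a\colon\Lambda\times U_a\to\RR^d,\qquad \phi_{a,1},\dots,\phi_{a,p}\colon\Lambda\times U_a\to\RR .
$$
For $\tau\in\Lambda$ put
$$
X_a(\tau)=\{x\in U_a:\phi_{a,i}(\tau,x)>0\text{ for all }i\},\qquad X(\tau)=\bigcup_{a}X_a(\tau).
$$

\begin{definition}\label{d.family}
These data form an \emph{analytic family of piecewise expanding maps} if, for every $\tau\in\Lambda$:
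\begin{enumerate}
\item[(p$_1$)] the sets $X_a(\tau)$ are pairwise disjoint and not all empty, $X_a(\tau)\subset K_a$, and $f_a(\tau,X_a(\tau))\subset\overline{X(\tau)}$;
\item[(p$_2$)] $D_x\phi_{a,i}(\tau,x)\ne0$ whenever $\phi_{a,i}(\tau,x)=0$;
\item[(p$_3$)] $f_a(\tau,\cdot)$ is a diffeomorphism onto its image, and $\|D_xf_a(\tau,x)^{-1}\|<1$ on $U_a$.
\end{enumerate}
We define $f_\tau(x)=f_a(\tau,x)$ for $x\in X_a(\tau)$.
\end{definition}

The boundaries of the pieces have measure zero, so almost every point of $X(\tau)$ has an infinite orbit in $X(\tau)$. The hypersurfaces bounding a piece may be tangent to one another. Pieces may be disconnected, and may appear or disappear as $\tau$ varies. Injectivity in (p$_3$) is locally no restriction, since pieces can be subdivided.

\begin{definition}\label{d.cycle}
A \emph{cycle} at $\tau_0$ is a periodic sequence of symbols $a_t$ and points $x_t\in U_{a_t}$ such that $f_{a_t}(\tau_0,x_t)=x_{t+1}$. By (p$_3$) and the implicit function theorem it has an analytic continuation $x_t(\tau)$. The functions
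$$
\Phi(\tau)=\phi_{a_0,i}(\tau,x_0(\tau))
$$
are called \emph{border functions}. There is a \emph{border collision} at $\tau_0$ if some border function vanishes at $\tau_0$ without vanishing identically near $\tau_0$.
\end{definition}

Thus cycles are periodic orbits of the extended branches. The smaller the sets $U_a$ are chosen, the fewer cycles there are. A cycle that remains on the border for all parameters does not count as a collision.

\subsection{Statistical stability}

Let $\cD_\tau\subset L^1(I)$ be the set of densities of absolutely continuous $f_\tau$-invariant probability measures. We do not assume that $\cD_\tau$ is a single point. The proofs will show that it is nonempty and has finitely many ergodic elements.

\begin{definition}
Let $\tau_*\in\Lambda'\subset\Lambda$ and $0<\gamma<1$. We say that $\tau_*$ is \emph{$\gamma$-stable in $\Lambda'$} if there is $C>0$ such that
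$$
\dist_{L^1}(\rho,\cD_{\tau_*})\le C|\tau-\tau_*|^\gamma
$$
for all $\tau\in\Lambda'$ near $\tau_*$ and all $\rho\in\cD_\tau$. If $\Lambda'=\Lambda$ we just say that $\tau_*$ is \emph{$\gamma$-stable}.
\end{definition}

A finite set $\cF$ of functions on a ball $\Lambda_0$ divides it into finitely many \emph{strata}: two parameters lie in the same stratum if the same elements of $\cF$ vanish at them.

\begin{maintheorem}\label{t.A}
Let $(f_\tau)_{\tau\in\Lambda}$ be an analytic family of piecewise expanding maps, let $\tau_0\in\Lambda$ and $0<\gamma<1$. There are an open ball $\Lambda_0$ around $\tau_0$ and a finite set $\cF$ of border functions, analytic on $\Lambda_0$, such that every $\tau_*\in\Lambda_0$ is $\gamma$-stable in its stratum. Moreover, the number of ergodic elements of $\cD_\tau$ is positive, finite, and upper semicontinuous on each stratum.
\end{maintheorem}

\begin{maincorollary}\label{c.B}
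For every analytic family of piecewise expanding maps the following hold.
\begin{enumerate}
\item A parameter with no border collision is $\gamma$-stable for every $\gamma<1$.
\item For each $\gamma<1$, the parameters that are not $\gamma$-stable are locally contained in the zero set of a nonzero analytic function. If $q=1$, they have no accumulation point in $\Lambda$.
\end{enumerate}
\end{maincorollary}

Exceptional parameters do occur; see Section~\ref{s.examples}. One cannot expect the exponent $\gamma=1$, since Lipschitz dependence already fails for piecewise expanding unimodal maps \cite{BS}. We do not describe the limit measures at an exceptional parameter, but we show that the densities can degenerate there only at a polynomial rate. Let $E_k$ denote conditional expectation with respect to the dyadic cubes of side $2^{-k}$.

\begin{maintheorem}\label{t.C}
In the setting of Theorem~\ref{t.A}, let $\Delta(\tau)$ be the smallest among $1$ and the nonzero numbers $|\Phi(\tau)|$, $\Phi\in\cF$. There are $C,\kappa>0$ such that
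$$
\|\rho-E_k\rho\|_1\le C\,\Delta(\tau)^{-\kappa}\,2^{-\gamma k}
$$
for all $\tau\in\Lambda_0$, $\rho\in\cD_\tau$ and $k\ge0$.
\end{maintheorem}

In the proofs we follow the radius of a ball around an orbit that has not been cut by the border, as in the growth lemmas of Chernov \cite{Ch} and the hyperbolic pre-balls of \cite{ABV}. The main step, Proposition~\ref{p.main}, shows that below a power of $\Delta(\tau)$ this ball is rarely cut, along every orbit. It rests on the Noetherian property of holomorphic functions of the point and the parameter together. Noetherian arguments with estimates are familiar from the theory of Bautin ideals \cite{FY}, and Noetherian arguments have also been used to bound intersection multiplicities in local dynamics \cite{SY}.

\section{Transfer operators}\label{s.transfer}

In this section we reduce the theorems to two uniform estimates. The transfer operator of $f_\tau$ is the positive contraction $\cL_\tau$ of $L^1(I)$ defined by
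$$
\int\psi\,\cL_\tau h\,dm=\int_{X(\tau)}(\psi\circ f_\tau)\,h\,dm,\qquad\psi\in L^\infty .
$$
The set $\cD_\tau$ consists of its nonnegative fixed points with integral one.

\subsection{A space of densities}

For $0<s<1$ let $\cB_s$ be the Banach space of those $h\in L^1(I)$ for which
$$
\|h\|_s=\|h\|_1+\sum_{k\ge0}2^{ks}\|h-E_kh\|_1<\infty .
$$
This is a Besov space. Its use through decompositions into indicator functions follows Arbieto and Smania \cite{AS}. The norm is lower semicontinuous on $L^1$, and the unit ball is compact in $L^1$.

Write $\ell(Q)$ for the side of a dyadic cube $Q$. For any $k_0\ge0$ we have $h=E_{k_0}h+\sum_{k>k_0}(E_kh-E_{k-1}h)$, and $\|E_kh-E_{k-1}h\|_1\le\|h-E_{k-1}h\|_1$. Hence each $h\in\cB_s$ can be written as
\begin{equation}\label{e.atoms}
h=\sum_{\ell(Q)\le2^{-k_0}}c_Q\one_Q,\qquad\text{with}\quad \sum_Q|c_Q|\,\ell(Q)^{-s}m(Q)\le2^{k_0s}\|h\|_1+2\|h\|_s .
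\end{equation}

\subsection{A criterion for stability}

The following is a standard perturbation argument, as in \cite{K,KL}. We include the short proof.

\begin{theorem}\label{t.criterion}
Let $\Lambda'\subset\Lambda$ and $0<s<1$. Assume that there are $C_0>0$, $N\ge1$ and a function $M\colon\Lambda'\to(0,\infty)$ such that, for all $\tau,\tau'\in\Lambda'$ and $h\in\cB_s$,
\begin{enumerate}
\item[(u$_1$)] $\|\cL_\tau h\|_s\le C_0\|h\|_s$ and $\|\cL_\tau h-\cL_{\tau'}h\|_1\le C_0|\tau-\tau'|^s\|h\|_s$;
\item[(u$_2$)] $\|\cL_\tau^Nh\|_s\le\frac12\|h\|_s+M(\tau)\|h\|_1$.
\end{enumerate}
Then, for each $\tau\in\Lambda'$, the number of ergodic elements of $\cD_\tau$ is positive and finite, and $\|\rho\|_s\le2M(\tau)$ for all $\rho\in\cD_\tau$. If $M$ is bounded near $\tau_*\in\Lambda'$, then that number is upper semicontinuous at $\tau_*$, and $\tau_*$ is $\gamma$-stable in $\Lambda'$ for every $\gamma<s$.
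\end{theorem}

\begin{proof}
By (u$_2$) we have $\|\cL_\tau^{jN}h\|_s\le2^{-j}\|h\|_s+2M(\tau)\|h\|_1$. Suppose that $h\in L^1$ is fixed by $\cL_\tau$. Then $\|\cL_\tau^{jN}E_kh-h\|_1\le\|E_kh-h\|_1$. Letting $j\to\infty$ and then $k\to\infty$, lower semicontinuity gives
\begin{equation}\label{e.fixed}
\|h\|_s\le2M(\tau)\|h\|_1 .
\end{equation}

Fix $\tau_*\in\Lambda'$ and put $\cL=\cL_{\tau_*}$. By the theorem of Ionescu Tulcea and Marinescu \cite{IM}, there are finitely many $\beta\in\CC$ of modulus one, finite rank projections $\Pi_\beta$ of $\cB_s$, and $0<\alpha<1$ such that
$$
\cL\Pi_\beta=\Pi_\beta\cL=\beta\Pi_\beta,\qquad \Big\|\cL^jh-\sum_\beta\beta^j\Pi_\beta h\Big\|_s\le C\alpha^j\|h\|_s .
$$
Each $\Pi_\beta$ is the limit of the averages of $\beta^{-j}\cL^j$, so it is an $L^1$-contraction. The projection $\Pi_1$ is positive and $\int\Pi_1h\,dm=\int_{X(\tau_*)}h\,dm$. So $\cD_{\tau_*}$ is nonempty. Its ergodic elements form a basis of the space of fixed points of $\cL$, which is the range of $\Pi_1$.

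Now let $\eps=|\tau-\tau_*|$ be small, and let $h$ be a fixed point of $\cL_\tau$ with $\|h\|_1=1$. If $M$ is bounded near $\tau_*$, then \eqref{e.fixed} and (u$_1$) give $\|\cL h-h\|_1\le C\eps^s$. Hence $\|\cL^jh-h\|_1\le Cj\eps^s$. Since $(\beta-1)\Pi_\beta h=\Pi_\beta(\cL h-h)$, we also have $\|\Pi_\beta h\|_1\le C\eps^s$ for $\beta\ne1$. Therefore
$$
\|h-\Pi_1h\|_1\le C(j+1)\eps^s+C\alpha^j\qquad\text{for all }j\ge1 .
$$
Taking $j$ of order $|\log\eps|$, we obtain $\|h-\Pi_1h\|_1\le C\eps^\gamma$. For small $\eps$ this shows that $\Pi_1$ is injective on the fixed points of $\cL_\tau$, which proves the semicontinuity. If $h\in\cD_\tau$, then the normalization of $\Pi_1h$ is an element of $\cD_{\tau_*}$ within $2C\eps^\gamma$ of $h$.
\end{proof}

\section{Inner radii and bounded distortion}\label{s.radii}

From now on we fix $\tau_0\in\Lambda$ and $0<s<1$. Choose numbers $1<\lambda<\lambda_1$ such that $\|D_xf_a(\tau_0,x)^{-1}\|<\lambda_1^{-1}$ for all $a\in\cA$ and $x\in K_a$. Then choose a closed ball $\Lambda_1\subset\Lambda$ around $\tau_0$ and $0<\delta<1$ such that the closed $\delta$-neighborhood $K_a'$ of $K_a$ lies in $U_a$, and the same bound holds on $\Lambda_1\times K'_a$. Multiplying the $\phi_{a,i}$ by a positive constant, we may assume that $\|D_x\phi_{a,i}\|\le1$ on $\Lambda_1\times K_a'$.

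In this section $\tau\in\Lambda_1$, and constants do not depend on $\tau$. For $x\in X_a(\tau)$ put
$$
b(x)=\min\{\delta,\phi_{a,1}(\tau,x),\dots,\phi_{a,p}(\tau,x)\}.
$$
The open ball $B(x,b(x))$ is contained in $X_a(\tau)$, and $b$ is $1$-Lipschitz on it.

\begin{lemma}\label{l.thin}
There is $C>0$ such that, for every ball $B$ of radius $r$ and every $\eps>0$,
$$
m\{x\in B\cap X(\tau):b(x)<\eps\}\le C\eps r^{d-1},\qquad \int_{B\cap X(\tau)}\max\{1,r/b\}^s\,dm\le Cr^d .
$$
\end{lemma}

\begin{proof}
By (p$_2$) and compactness there is $0<c<\delta$ with the following property. The part of $\Lambda_1\times K_a$ where $|\phi_{a,i}|<c$ is covered by finitely many coordinate boxes, on each of which some $\partial\phi_{a,i}/\partial x_j$ is bounded away from zero. For $\eps\le c$ the first bound follows from Fubini's Theorem. For $\eps>c$ it is trivial. The second bound follows from the first, because $s<1$.
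\end{proof}

Fix an open dyadic cube $Q\subset I$ of side $\ell$. We write $x_t=f_\tau^t(x)$. For $w\in\cA^n$, let $Q_w$ be the set of $x\in Q$ such that $x_t\in X_{w_t}(\tau)$ for $0\le t<n$. Then $f_\tau^n$ maps $Q_w$ diffeomorphically onto an open set $F_w\subset I$. Let $J_w\colon F_w\to(0,\infty)$ be the Jacobian of the inverse map.

\begin{definition}
The \emph{inner radii} of $x\in Q$ are defined by
$$
r_0(x)=\dist(x,\partial Q),\qquad r_{t+1}(x)=\lambda\min\{r_t(x),b(x_t)\}.
$$
We say that $t$ is a \emph{cutting time} for $x$ if $b(x_t)<r_t(x)$.
\end{definition}

Put $\zeta_t=\lambda r_t/r_{t+1}=\max\{1,r_t/b(x_t)\}$, which equals $1$ unless $t$ is a cutting time. Note that $r_t\le\lambda$ and
\begin{equation}\label{e.radii}
r_t=\min\Big\{\lambda^tr_0,\ \min_{u<t}\lambda^{t-u}b(x_u)\Big\}=\lambda^tr_0\prod_{u<t}\zeta_u^{-1}.
\end{equation}

\begin{lemma}\label{l.distortion}
There is $C>0$ such that, for all $n\ge0$, $w\in\cA^n$ and $x\in Q_w$:
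\begin{enumerate}
\item $B(x_n,r_n(x))\subset F_w$;
\item if $y\in Q_w$ and $|y_n-x_n|<r_n(x)/2$, then
$$
\Big|\log\frac{J_w(y_n)}{J_w(x_n)}\Big|\le C|y_n-x_n|,\qquad \sum_{t=0}^n\Big|\log\frac{r_t(y)}{r_t(x)}\Big|\le C .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R=\min\{r_t(x),b(x_t)\}$. The ball $B(x_t,R)$ lies in a single piece. Lifting segments, we see that its image contains $B(x_{t+1},\lambda_1R)$, and that the inverse branch contracts this ball by $\lambda_1^{-1}$. Since $r_{t+1}(x)=\lambda R<\lambda_1R$, the first item follows by induction on $n$.

For $y$ as in the second item, the same argument gives $y_t\in B(x_t,b(x_t))$ for $t<n$, and $|y_t-x_t|\le\lambda_1^{t-n}|y_n-x_n|$. Summing over $t$ gives the bound for $J_w$. By the first equality in \eqref{e.radii},
$$
|r_t(y)-r_t(x)|\le\lambda_1^{t-n}|y_n-x_n|\le\tfrac12\lambda_1^{t-n}r_n(x)\le\tfrac12(\lambda/\lambda_1)^{n-t}r_t(x).
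$$
As $\lambda<\lambda_1$, the remaining sum is bounded.
\end{proof}

The next lemma says that each cutting time costs only a bounded factor on average.

\begin{lemma}\label{l.moment}
There is $C_1\ge1$ such that, for every $Q$ and every finite set $T$ of nonnegative integers,
$$
\int_{Q\cap X(\tau)}r_0^{-s}\prod_{t\in T}\zeta_t^s\,dm\le C_1^{\#T+1}\,\ell^{-s}m(Q).
$$
\end{lemma}

\begin{proof}
We use induction on $\#T$, starting from $\int_Qr_0^{-s}\,dm\le C\ell^{-s}m(Q)$. Let $n=\max T$ and $W=r_0^{-s}\prod_{t\in T,\,t<n}\zeta_t^s$. For $w\in\cA^n$ define functions on $F_w$ by
$$
H(x_n)=J_w(x_n)W(x),\qquad r(x_n)=r_n(x),\qquad x\in Q_w.
$$
It is enough to show that
\begin{equation}\label{e.vitali}
\int_{F_w\cap X(\tau)}H\,\max\{1,r/b\}^s\,dm\le C\int_{F_w}H\,dm ,
\end{equation}
since we may then change variables and sum over $w$.

By Lemma~\ref{l.distortion}, each ball $B(z,r(z)/2)$ with $z\in F_w$ lies in $F_w$, and both $H$ and $r$ vary on it by a bounded factor, independent of $n$ and $T$. By Vitali's covering lemma there are disjoint balls $B_j'=B(z_j,r(z_j)/10)$ such that the balls $B_j=B(z_j,r(z_j)/2)$ cover $F_w$. By Lemma~\ref{l.thin},
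$$
\int_{B_j\cap X(\tau)}H\,\max\{1,r/b\}^s\,dm\le CH(z_j)\,m(B_j)\le C\int_{B_j'}H\,dm .
$$
Summing over $j$ we get \eqref{e.vitali}.
\end{proof}

\begin{lemma}\label{l.norm}
There is $C_2>0$ such that, for every $Q$ and every $n\ge1$,
$$
\|\cL_\tau^n\one_Q\|_s\le C_2\int_{Q\cap X(\tau)}r_n^{-s}\,dm .
$$
\end{lemma}

\begin{proof}
We have $\cL_\tau^n\one_Q=\sum_{w\in\cA^n}J_w\one_{F_w}$. Fix $w$, put $h=J_w\one_{F_w}$, and let $P$ be an open dyadic cube of side $2^{-k}$.

If $P\subset F_w$, then $\log h$ is $C$-Lipschitz on $P$ by Lemma~\ref{l.distortion}, and so $\int_P|h-E_kh|\le C2^{-k}\int_Ph$. Otherwise we use $\int_P|h-E_kh|\le2\int_Ph$. In this case the first item of Lemma~\ref{l.distortion} shows that $r_n(x)\le\sqrt d\,2^{-k}$ whenever $x\in Q_w$ and $x_n\in P$. Hence
$$
\|h\|_s\le\int_{Q_w}\Big(1+\sum_{k\ge0}2^{ks}\big(C2^{-k}+2\cdot\one_{\{r_n\le\sqrt d\,2^{-k}\}}\big)\Big)dm\le C\int_{Q_w}r_n^{-s}\,dm .
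$$
It remains to sum over $w$.
\end{proof}

\section{Frequency of cutting times}\label{s.frequency}

We now show that cutting times are rare while the inner radius is small. This is the only place where analyticity is used.

\subsection{Families of holomorphic functions}

We need Cartan's division theorem with bounds, in the following form; see \cite[Chapter~II, Section~D]{GR}. Let $R_1,\dots,R_k$ be holomorphic on an open set $\Omega\subset\CC^v$ and let $z\in\Omega$. There are a neighborhood $\Omega'\subset\Omega$ of $z$ and $C>0$ such that every bounded holomorphic function $P$ on $\Omega$, whose germ at $z$ lies in the ideal generated by the $R_j$, can be written on $\Omega'$ as $\sum h_jR_j$, with $h_j$ holomorphic and $|h_j|\le C\sup_\Omega|P|$.

\begin{lemma}\label{l.noether}
Let $\cH$ be a nonempty family of bounded holomorphic functions on an open set $\Omega\subset\CC^v$, and let $Z\subset\Omega$ be compact. There are a finite set $\cH_0\subset\cH$ and $C>0$ such that
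$$
|P(z)|\le C\,\sup_\Omega|P|\cdot\max_{R\in\cH_0}|R(z)|\qquad\text{for all }P\in\cH\text{ and }z\in Z .
$$
\end{lemma}

\begin{proof}
The ring of germs at a point of $Z$ is Noetherian, so the ideal generated there by $\cH$ is generated by finitely many elements of $\cH$. Cartan's theorem gives the inequality near that point. Now cover $Z$ by finitely many such neighborhoods.
\end{proof}

\subsection{Inverse branches}\label{s.branches}

By compactness and the implicit function theorem there are $\delta_1>0$ and $L\ge1$ with the following properties, for all $a\in\cA$ and $c\in K_a$. The functions $\phi_{a,i}$ extend holomorphically, with bounded derivatives, to the complex domain $|\tau-\tau_0|<3\delta_1$, $|y-c|<3\delta_1$. On the complex domain $|\tau-\tau_0|<3\delta_1$, $|y-f_a(\tau_0,c)|<3\delta_1$ there is a holomorphic map $g_{a,c}(\tau,y)$ with
$$
g_{a,c}(\tau_0,f_a(\tau_0,c))=c,\qquad\|D_yg_{a,c}\|\le\lambda_1^{-1},\qquad\|D_\tau g_{a,c}\|\le L,
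$$
which at real points takes values in $U_a$ and inverts $f_a(\tau,\cdot)$. We also take $L$ to bound the first derivatives of $f_a$ and $\phi_{a,i}$ on $\Lambda_1\times K_a'$.

Fix $0<\eta<\delta$, less than the radius of $\Lambda_1$, such that $5L\eta<(1-\lambda_1^{-1})\delta_1$. Let $\Lambda_0$ be the real open ball of radius $\eta$ around $\tau_0$. Choose a finite $\eta$-dense subset of each $K_a$, and let $\cE$ be the set of pairs $e=(a,c)$ with $c$ in the subset chosen for $K_a$. For such $e$ consider the complex sets
$$
\Omega_e=\{|\tau-\tau_0|<2\eta,\ |y-c|<2\delta_1\},\qquad Z_e=\{|\tau-\tau_0|\le\eta,\ |y-c|\le\delta_1\},
$$
and the map $G_e(\tau,y)=(\tau,g_{a,c}(\tau,y))$.

For $e'=(a',c')$ we write $e\to e'$ if $|f_a(\tau_0,c)-c'|\le3L\eta$. In this case, by the choice of $\eta$, the map $g_{a,c}(\tau,\cdot)$ sends the closed ball of radius $R$ around $c'$ into the open ball of radius $R$ around $c$, whenever $\delta_1\le R\le2\delta_1$ and $|\tau-\tau_0|<2\eta$. Thus
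$$
G_e(\Omega_{e'})\subset\Omega_e,\qquad G_e(Z_{e'})\subset Z_e,
$$
and $G_e$ contracts the second coordinate by $\lambda_1^{-1}$. A \emph{path} is a sequence $e_t=(a_t,c_t)$ with $e_t\to e_{t+1}$.

Every orbit $(x_t)$ of $f_\tau$ with $\tau\in\Lambda_0$ is coded by a path. Indeed, take $a_t$ with $x_t\in X_{a_t}(\tau)$, and $c_t$ within $\eta$ of $x_t$. Then $e_t\to e_{t+1}$ and, by the injectivity in (p$_3$),
\begin{equation}\label{e.code}
(\tau,x_t)\in Z_{e_t},\qquad G_{e_t}(\tau,x_{t+1})=(\tau,x_t).
\end{equation}

Let $w=e_0\dots e_{k-1}$ be a \emph{closed} path, meaning that $e_{k-1}\to e_0$. For each $\tau$ the map $G_w=G_{e_0}\circ\dots\circ G_{e_{k-1}}$ has a unique fixed point $(\tau,\xi_w(\tau))$. The function $\xi_w$ is a uniform limit of iterates, so it is holomorphic on $|\tau-\tau_0|<2\eta$. For real $\tau$ it is real and belongs to a cycle. Hence
$$
\Phi_{w,i}(\tau)=\phi_{a_0,i}(\tau,\xi_w(\tau))
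$$
is a border function. Let $\cF_n$ be the finite set of these functions for closed paths of length at most $n$. For $\tau\in\Lambda_0$, let $\Delta_n(\tau)$ be the smallest among $1$ and the nonzero numbers $|\Phi(\tau)|$, $\Phi\in\cF_n$, and put
$$
\eps_n(\tau)=\big(\delta\,\Delta_n(\tau)/2\big)^n .
$$

\subsection{The main estimate}

\begin{proposition}\label{p.main}
For every $\theta>0$ there is $n\ge1$ with the following property. Let $\tau\in\Lambda_0$, let $x_0,\dots,x_{n-1}\in X(\tau)$ be an orbit segment of $f_\tau$, and let $T\subset\{0,\dots,n-1\}$ satisfy
\begin{equation}\label{e.descending}
b(x_t)\le\eps_n(\tau)\quad\text{and}\quad b(x_j)\le\lambda^{j-t}\,b(x_t)\qquad\text{for all }t\le j\text{ in }T.
\end{equation}
Then $\#T\le\theta n$.
\end{proposition}

\begin{proof}
Suppose that for every $n$ there are a parameter $\tau_n$, an orbit segment and a set $T_n$ satisfying \eqref{e.descending}, with $\#T_n>\theta n$. Write $\eps_n=\eps_n(\tau_n)$. Code the segment by a path $(e_t)$. Since $\eps_n<\delta$, for each $t\in T_n$ there is an index $i_t\ge1$ such that $b(x_t)=\phi_{a_t,i_t}(\tau_n,x_t)$. Put $i_t=0$ for $t\notin T_n$. This gives a word $u^n$ of length $n$ in the finite alphabet $\cE\times\{0,\dots,p\}$.

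\medskip
\noindent\emph{Step 1. Passing to the limit.}
Let $\sigma$ be the two-sided shift on this alphabet. Along a subsequence, to which $n$ is restricted from now on, the invariant probability measures on the periodic orbits generated by the $u^n$ converge to an invariant measure $\nu$. Given a sequence $\omega=(e_t,i_t)_{t\in\ZZ}$, we call $t$ \emph{marked} if $i_t\ne0$. The time $0$ is marked with $\nu$-probability at least $\theta$. By Poincar\'e recurrence, a set of sequences of positive measure have infinitely many marked negative times. We will show that almost every $\omega$ has only finitely many, which is a contradiction.

Let $\omega\in\supp\nu$. Each finite block of $\omega$ has positive measure, so it occurs in $u^n$ for all large $n$. In particular $(e_t)$ is a path. For $t<0$ define a bounded holomorphic function on $\Omega_{e_0}$ by
$$
P_t^\omega=\phi_{a_t,i_t}\circ G_{e_t}\circ\dots\circ G_{e_{-1}}
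$$
if $t$ is marked, and by $P_t^\omega=0$ otherwise. We omit the superscript when there is no ambiguity. Fix $l\ge1$ and consider an occurrence in $u^n$ of the block of $\omega$ on $[-l,0]$. By \eqref{e.code} and \eqref{e.descending}, for all large $n$ there is a point $z_n\in Z_{e_0}$, with first coordinate $\tau_n$, such that
\begin{equation}\label{e.zn}
0<P_j(z_n)\le\eps_n\quad\text{and}\quad P_j(z_n)\le\lambda^{j-t}P_t(z_n)\qquad\text{for marked }-l\le t\le j<0 .
\end{equation}

Consider all the functions $\Phi_{w,i}$ that vanish at $\tau_n$ for every large $n$. Let $Y$ be their common zero set in the complex ball $|\tau-\tau_0|\le\eta$; it is the whole ball if there are none. By Lemma~\ref{l.noether}, finitely many of these functions suffice to define $Y$. Therefore
\begin{equation}\label{e.Y}
\tau_n\in Y\qquad\text{for all large }n .
\end{equation}

Finally, as $k\to\infty$ the second coordinate of $G_{e_0}\circ\dots\circ G_{e_{k-1}}(\tau,c_k)$ converges uniformly to a holomorphic function $\pi(\tau)$ on $|\tau-\tau_0|<2\eta$, with $|\pi(\tau)-c_0|\le\delta_1$.

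\medskip
\noindent\emph{Step 2. For $\nu$-almost every $\omega$ we have $P_t(\tau,\pi(\tau))=0$ for all $t<0$ and $\tau\in Y$.}
Put $V_l^\omega=\max_{-l\le t<0}|P_t^\omega|$. Let $A_l$ be the set of $\omega\in\supp\nu$ such that, for every $t<0$, the function $|P_t^\omega|$ is bounded on $Z_{e_0}$ by a constant multiple of $V_l^\omega$. The constant may depend on $t$. For each $t$ this condition involves finitely many coordinates of $\omega$, so $A_l$ is closed. The sets $A_l$ increase with $l$, and they cover $\supp\nu$ by Lemma~\ref{l.noether}.

By Poincar\'e recurrence, almost every $\omega$ has the following property. For each $l$ with $\omega\in A_l$ there are arbitrarily large $k$ such that $\sigma^k\omega\in A_l$ and $\sigma^k\omega$ agrees with $\omega$ on $[-l,0]$. Fix such $\omega$, $l$ and $k\ge l$. Then $w=e_0\dots e_{k-1}$ is a closed path, and $V_l^{\sigma^k\omega}=V_l^\omega$. We denote this function by $V$. For $t<0$ we have
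$$
P_t^\omega\circ G_w=P_{t-k}^{\sigma^k\omega}.
$$
Since $\sigma^k\omega\in A_l$, it follows that
$$
V\circ G_w\le C\,V\qquad\text{on }Z_{e_0},
$$
for some $C\ge2$. Here and in the rest of this step constants may depend on $\omega$, $l$ and $k$, but not on $n$.

Take $z_n$ as in \eqref{e.zn}, so that $V(z_n)\le\eps_n$. The point $G_w^j(z_n)$ lies within $2\delta_1\lambda_1^{-j}$ of $(\tau_n,\xi_w(\tau_n))$, and $V$ is Lipschitz on $Z_{e_0}$. Hence
$$
V(\tau_n,\xi_w(\tau_n))\le C^j\eps_n+C'\lambda_1^{-j}\qquad\text{for all }j\ge0 .
$$
Let $j$ be the integer part of $|\log\eps_n|/(2\log C)$. We get $c,C''>0$ such that, for large $n$,
\begin{equation}\label{e.small}
V(\tau_n,\xi_w(\tau_n))\le C''\eps_n^{c}\le C''2^{-cn}\Delta_n(\tau_n)^{cn}<\Delta_n(\tau_n).
\end{equation}

Let $t\in[-l,-1]$ be marked. Because $e_t\dots e_{-1}=e_{k+t}\dots e_{k-1}$, the function
$$
\Phi(\tau)=P_t(\tau,\xi_w(\tau))
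$$
equals $\Phi_{w',i_t}$ for a cyclic permutation $w'$ of $w$. So $\Phi\in\cF_n$ for $n\ge k$. By \eqref{e.small} and the definition of $\Delta_n$, we must have $\Phi(\tau_n)=0$ for all large $n$. Thus $\Phi$ vanishes on $Y$.

Now let $k\to\infty$ along the recurrence times. As $|\xi_w-\pi|\le2\delta_1\lambda_1^{-k}$, we obtain $P_t(\tau,\pi(\tau))=0$ for $\tau\in Y$ and $-l\le t<0$. Since $l$ can be arbitrarily large, this completes Step~2.

\medskip
\noindent\emph{Step 3. Conclusion.}
Fix $\omega$ as in Step~2, and define on $\Omega_{e_0}$
$$
\widetilde P_t(\tau,y)=P_t(\tau,y)-P_t(\tau,\pi(\tau)),\qquad t<0 .
$$
Since the inverse branches contract the second coordinate, $\sup|\widetilde P_t|\le C\lambda_1^{-|t|}$. Apply Lemma~\ref{l.noether} to the family $(\widetilde P_t)_{t<0}$. There are $l_0\ge1$ and $C>0$, independent of $t$, such that
\begin{equation}\label{e.decay}
|\widetilde P_t|\le C\lambda_1^{-|t|}\max_{-l_0\le j<0}|\widetilde P_j|\qquad\text{on }Z_{e_0},\text{ for all }t<0 .
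\end{equation}
Let $t<-l_0$ be marked. Take $n$ large, and $z_n$ as in \eqref{e.zn} with $l=|t|$. By \eqref{e.Y} and Step~2 we have $\widetilde P_j(z_n)=P_j(z_n)$ for all $j<0$. So \eqref{e.decay} and \eqref{e.zn} give
$$
0<P_t(z_n)\le C\lambda_1^{-|t|}\max_{-l_0\le j<0}P_j(z_n)\le C(\lambda/\lambda_1)^{|t|}\,P_t(z_n).
$$
Hence $(\lambda_1/\lambda)^{|t|}\le C$. Therefore $\omega$ has only finitely many marked negative times.
\end{proof}

\section{Uniform estimates}\label{s.uniform}

We now verify the conditions of Theorem~\ref{t.criterion} on the ball $\Lambda_0$.

\begin{lemma}\label{l.u1}
Condition \textup{(u$_1$)} holds on $\Lambda_0$.
\end{lemma}

\begin{proof}
By \eqref{e.atoms} with $k_0=0$, it suffices to show that every dyadic cube $Q$ of side $\ell$ satisfies
$$
\|\cL_\tau\one_Q\|_s\le C\ell^{-s}m(Q),\qquad\|\cL_\tau\one_Q-\cL_{\tau'}\one_Q\|_1\le C\eps^s\ell^{-s}m(Q),
$$
where $\eps=|\tau-\tau'|$. The first bound follows from Lemmas~\ref{l.norm} and~\ref{l.moment}, since $r_1^{-s}\le r_0^{-s}\zeta_0^s$.

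For the second bound, let $x\in Q\cap X_a(\tau)$ be such that $r_0(x)$ and $b(x)$, computed for $\tau$, both exceed $3L\eps$. As $f_a(\tau',\cdot)$ is expanding, there is $x'$ with $|x'-x|\le L\eps$ and $f_a(\tau',x')=f_a(\tau,x)$. Then $x'\in Q\cap X_a(\tau')$, and the Jacobians of the two maps at $x$ and $x'$ have ratio $1+O(\eps)$. By Lemma~\ref{l.thin}, the remaining points of $Q\cap X_a(\tau)$ have measure at most $C\eps\ell^{d-1}$. Comparing the two operators branch by branch, we get
$$
\int(\cL_\tau\one_Q-\cL_{\tau'}\one_Q)^+\,dm\le C\eps\ell^{d-1}.
$$
The same holds with $\tau$ and $\tau'$ interchanged. Together with the trivial bound $2m(Q)$, this gives $\|\cL_\tau\one_Q-\cL_{\tau'}\one_Q\|_1\le C\min\{1,\eps/\ell\}\,m(Q)$, which is enough.
\end{proof}

\begin{proposition}\label{p.u2}
There are $n,N\ge1$ and $C>0$ such that \textup{(u$_2$)} holds on $\Lambda_0$ with $M(\tau)=C\Delta_n(\tau)^{-ns}$.
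\end{proposition}

\begin{proof}
Let $C_1$ and $C_2$ be given by Lemmas~\ref{l.moment} and~\ref{l.norm}. First choose $0<\theta<1/2$ so small that
$$
\theta^{-\theta}(1-\theta)^{-(1-\theta)}\,C_1^\theta\le\lambda^{s/2}.
$$
By the usual bound for binomial sums, $\sum_{k\le\theta N}\binom NkC_1^k\le\lambda^{sN/2}$ for every $N$. Next let $n$ be given by Proposition~\ref{p.main} for this $\theta$. Finally let $N$ be a multiple of $n$ such that $C_1C_2\lambda^{-sN/2}\le1/4$.

Fix $\tau\in\Lambda_0$, and let $k_0$ be the least integer with $2^{-k_0}\le\lambda^{-N}\eps_n(\tau)$. Take a dyadic cube $Q$ of side $\ell\le2^{-k_0}$. For almost every $x\in Q\cap X(\tau)$, the set $T(x)$ of cutting times less than $N$ is well defined. If $t<j$ belong to $T(x)$, then \eqref{e.radii} gives
$$
b(x_j)<r_j(x)\le\lambda^{j-t}b(x_t).
$$
Moreover $b(x_t)<r_t(x)\le\lambda^N\ell\le\eps_n(\tau)$ for every $t\in T(x)$. So we may apply Proposition~\ref{p.main} to each of the $N/n$ consecutive blocks of length $n$. It follows that $\#T(x)\le\theta N$, and by \eqref{e.radii}
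$$
r_N^{-s}\le\lambda^{-sN}\sum_{T}r_0^{-s}\prod_{t\in T}\zeta_t^s ,
$$
where $T$ runs over the subsets of $\{0,\dots,N-1\}$ with at most $\theta N$ elements. Lemmas~\ref{l.norm} and~\ref{l.moment} now yield
$$
\|\cL_\tau^N\one_Q\|_s\le C_2\lambda^{-sN}\sum_{k\le\theta N}\binom NkC_1^{k+1}\,\ell^{-s}m(Q)\le\tfrac14\,\ell^{-s}m(Q).
$$
Applying this to the decomposition \eqref{e.atoms}, we obtain
$$
\|\cL_\tau^Nh\|_s\le\tfrac12\|h\|_s+\tfrac14\,2^{k_0s}\|h\|_1 .
$$
By the choice of $k_0$ we have $2^{k_0s}\le C\Delta_n(\tau)^{-ns}$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t.A} and~\ref{t.C}]
Given $\gamma<1$, take $\gamma<s<1$. Let $n$ be as in Proposition~\ref{p.u2} and put $\cF=\cF_n$, so that $\Delta=\Delta_n$. On each stratum, $\Delta$ is the minimum of a fixed finite collection of positive continuous functions. Hence $M$ is locally bounded on each stratum. Theorem~\ref{t.A} follows by applying Theorem~\ref{t.criterion} to the strata. The same theorem gives $\|\rho\|_s\le C\Delta(\tau)^{-ns}$ for all $\tau\in\Lambda_0$ and $\rho\in\cD_\tau$, and this implies Theorem~\ref{t.C}.
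\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.B}]
Let $\Psi$ be the product of those elements of $\cF$ that do not vanish identically on $\Lambda_0$. Then $\Psi$ is a nonzero analytic function, and $\{\Psi\ne0\}$ is an open stratum. So all of its points are $\gamma$-stable. This proves the second item, as the zeros of $\Psi$ are isolated when $q=1$. If there is no border collision at $\tau_0$, then $\Psi(\tau_0)\ne0$ for every choice of $\gamma$. This proves the first item.
\end{proof}

\begin{remark}
On compact subsets of a stratum, the estimates (u$_1$) and (u$_2$) are the hypotheses of the perturbation theorem of Keller and Liverani \cite{KL}. So the eigenvalues of $\cL_\tau$ near the unit circle are also stable along strata.
\end{remark}

\section{Examples}\label{s.examples}

We give two families to which the results apply, and one showing that exceptional parameters cannot be avoided. Where necessary, the phase space is understood to be rescaled into $I$.

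\subsection{Maps modulo one}

Let $F_\tau$ be a map from a neighborhood of $I$ to $\RR^d$, jointly analytic in $(\tau,x)$, with $\|DF_\tau^{-1}\|<1$. Define $f_\tau=F_\tau\bmod\ZZ^d$. Restrict $\tau$ to a small ball, and cut $I$ into cubes near each of which $F_\tau$ is injective. The pieces are then defined by the affine equations of these cubes and by inequalities $k_j<F_{\tau,j}<k_j+1$, with $k\in\ZZ^d$ and $F_{\tau,j}$ the coordinates of $F_\tau$. Condition (p$_2$) holds because $DF_\tau$ is invertible.

Thus every such family with one parameter is $\gamma$-stable outside a discrete set, in any dimension and however weak the expansion is. If $F_\tau(0)=0$ for all $\tau$, then every map in the family has a fixed point at a corner of the partition. This is no obstacle, since the corresponding border functions vanish identically.

\subsection{Two-dimensional tent maps}

On the triangle with vertices $(0,0)$, $(2,0)$ and $(1,1)$, consider the maps
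$$
f_\tau(x,y)=
\begin{cases}
\tau\,(x+y,\ x-y), & x<1,\\
\tau\,(2-x+y,\ 2-x-y), & x>1.
\end{cases}
$$
Both branches are similarities of ratio $\sqrt2\,\tau$, so $f_\tau$ is expanding for $\tau>1/\sqrt2$. Statistical stability was proved in \cite{APV} for $\tau$ in an interval $[\tau_1,1]$, with $\tau_1\approx0.88$, and H\"older continuity on the same interval in \cite{AE}. By Corollary~\ref{c.B}, for each $\gamma<1$ all parameters in the whole range $(1/\sqrt2,1)$ are $\gamma$-stable, except possibly for a set with no accumulation point in that interval.

\subsection{An exceptional parameter}

The following example uses the mechanism found by Keller \cite{K}. For $|\tau|<1/4$, let $f_\tau$ be the odd map of $[-1,1]$ given by
$$
f_\tau(x)=\tfrac32x-\tau\quad\text{for }0<x<\tfrac12,\qquad f_\tau(x)=4x-3\quad\text{for }\tfrac12<x<1 .
$$
The first branch has the fixed point $2\tau$, which collides with the border point $0$ at $\tau=0$.

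For $\tau>0$ the interval $[-\tau,\tau]$ is forward invariant. Applying the projection $\Pi_1$ of Section~\ref{s.transfer} to its normalized indicator function, we get $\rho_\tau\in\cD_\tau$ supported in $[-\tau,\tau]$. Since $\cD_0$ is compact in $L^1$, we have $\dist_{L^1}(\rho_\tau,\cD_0)\to2$ as $\tau\to0$. So the parameter $0$ is not statistically stable. Also $\|\rho_\tau-E_k\rho_\tau\|_1\ge1$ as long as $2^{-k}$ exceeds a fixed multiple of $\tau$, so the factor $\Delta(\tau)^{-\kappa}$ in Theorem~\ref{t.C} cannot be removed. Taking products with the doubling map gives examples in every dimension.

\end{document}
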